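\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{tikz}
\usepackage[a4paper,left=2.25cm,right=2.25cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{ex}{Example}

\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\eq}{eq}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newcommand\ket[1]{|#1\rangle}
\newcommand\NN{\mathbb Z_{\geq0}}
\newcommand\cO{\mathcal O}
\newcommand\cZ{\mathcal Z}
\newcommand\Sch{\mathfrak S}
\newcommand\no{\varnothing}

\title[Quantum $K$-theoretic Littlewood--Richardson coefficients]
{Littlewood--Richardson coefficients for equivariant quantum $K$-theory from integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}We give a positive puzzle rule for all structure constants of the equivariant quantum $K$-theory ring of a Grassmannian, and thereby prove their conjectured positivity. The two factors may carry independent secondary alphabets. The puzzles arise from a degeneration of the vector--spinor $R$-matrix of type $D$. The same model yields rules for two families of products of double Grothendieck polynomials, which contain the two-step, separated descent and almost separated descent cases.
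\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The structure constants of the equivariant $K$-theory of the Grassmannian $Gr(k,n)$ are positive in the sense of Anderson, Griffeth and Miller \cite{AGM}. Rules exhibiting this were found by Pechenik and Yong \cite{PY} and by Wheeler and Zinn-Justin \cite{WZJ}. The rule of \cite{WZJ} is a sum over puzzles with local tiling conditions, generalizing those of Knutson and Tao \cite{KT}, and its proof rests on the Yang--Baxter equation. We extend that result in two directions.

The first is equivariant quantum $K$-theory, studied for Grassmannians by Buch and Mihalcea \cite{BM}. Its structure constants are conjectured to be positive in the same sense \cite[Conj.~2.2]{BCMP18}. In quantum cohomology, the reduction of \cite{BKT} turns two-step puzzles \cite{BKPT,Buch} into a positive rule. The corresponding reduction in $K$-theory \cite{BM} leaves a sum with cancellations. Non-equivariantly, the signs were established geometrically in \cite{BCMP22}, and there are positive rules for Pieri products \cite{BM}, for hooks \cite{Ham} and for $k=3$ \cite{LLSY}. Equivariantly, there are positive Chevalley and Pieri rules \cite{BCMP18,FGLX}, and formulae for all coefficients which are not cancellation-free \cite{GKM}.

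Our Theorem~\ref{thm:Q} is a cancellation-free rule for all coefficients, in all degrees. It proves the positivity conjecture for every $Gr(k,n)$ (Corollary~\ref{cor:Q}). To our knowledge the rule is new even non-equivariantly.

The second direction is flag varieties. Knutson and Zinn-Justin gave equivariant $K$-theoretic rules for two-step flags \cite{KZJ1} and for separated descents \cite{KZJ3}. They gave non-equivariant ones for three-step flags \cite{KZJ1} and for almost separated descents \cite{KZJ3}. Fan, Guo and Xiong \cite{FGX} treated separated descents with independent secondary alphabets, a setting in which positivity is conjectural in general \cite[Conj.~2.12]{GX}; see \cite{Sam1,Sam2} for further cases. Our Theorem~\ref{thm:flag} covers all of these puzzle cases except three-step flags, always with independent alphabets. It also covers products whose descent sets overlap in arbitrarily many places. For almost separated descents our rule is positive with independent alphabets, but it can have cancellations once the alphabets are identified (Section~\ref{sec:open}).

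\subsection{Methodology}
The argument has three stages.

{\bf 1.} We write down the $R$-matrix of a vector and a half-spin representation of a quantum affine algebra of type $D$. After a twist it has a limit at $q=0$, which defines our tiles. Obtaining Schubert puzzles from such limits is an idea of \cite{KZJ1}, and our triangles are variants of the almost separated descent pieces of \cite{KZJ3}. The new ingredients are an equivariant tile between a vector line and a spinor line, and a family of choices of $K$-triangles.

{\bf 2.} The Yang--Baxter equation gives Demazure recursions in each of the two alphabets. As in \cite{FGX}, these reduce a product rule to one extreme boundary condition.

{\bf 3.} We evaluate that boundary condition. In the quantum case the boundary words resemble those of \cite{BKT}, but one of them uses two opposite weights of the vector representation. The resulting partition function is matched with a Seidel product.

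Besides standard properties of Grothendieck polynomials, we quote the irreducibility of generic tensor products (Section~\ref{sec:ybe}) and two facts about the quantum product (Section~\ref{sec:proofQ}).

\subsection{Layout of paper}
Section~\ref{sec:results} defines the puzzles and states the theorems. Section~\ref{sec:model} constructs the model and derives the recursions. Section~\ref{sec:proofs} contains the proofs of the theorems, and Section~\ref{sec:disc} describes what remains open.

\subsection{Young diagrams and other notation}
Fix $1\le k<n$ and put $l=n-k$. As in \cite{WZJ}, a Young diagram $\lambda$ in the $k\times l$ rectangle is identified with its frame, a $k$-element subset of $\{1,\dots,n\}$. The empty diagram is $\{1,\dots,k\}$, the full rectangle is $\bullet=\{l+1,\dots,n\}$, and adding a box replaces some $i$ by $i+1$. The number of boxes is $|\lambda|$, and the length of a permutation $w$ is $\ell(w)$. The symbol $[P]$ is $1$ if the statement $P$ holds and $0$ otherwise.

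\section{Main results}\label{sec:results}

\subsection{Grothendieck polynomials}
Permutations act on the alphabet $t=(t_1,\dots,t_n)$. Let $D_i=(t_i-t_{i+1})^{-1}(t_i-t_{i+1}s_i)$, and let $D^y_i$ be the same operator in a second alphabet $y$. The double Grothendieck polynomials $G^w=G^w(x;t)$, $w\in\mathcal S_n$, are given by $G^{n\cdots21}=\prod_{i+j\le n}(1-x_i/t_j)$ and $G^{s_iw}=D_iG^w$ for $s_iw<w$. With $\zeta=t_i/t_{i+1}$, they satisfy
\begin{equation}\label{eq:left}
s_iG^w=\begin{cases}\zeta\,G^w+(1-\zeta)\,G^{s_iw}&\text{if }s_iw<w,\\ G^w&\text{if }s_iw>w.\end{cases}
\end{equation}
They represent the Schubert basis of the equivariant $K$-theory of the flag variety. We work in that ring, with the $y_j^{\pm1}$ adjoined, and use the following standard facts.
\begin{itemize}
\item A product $f(x)\,G^v$ involves only the $G^w$ with $w\ge v$. The coefficient of $G^v$ in it is $f(t_{v(1)},\dots,t_{v(n)})$.
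\item If the code $(a_1,a_2,\dots)$ of $u$ is weakly decreasing, then $G^u(x;y)=\prod_i\prod_{j\le a_i}(1-x_i/y_j)$.
\item For an interval $P$ of positions, the isobaric symmetrizer $\Pi_P$ in the variables $x_i$, $i\in P$, sends $G^w$ to $G^{\bar w}$, where $\bar w$ is $w$ sorted increasingly on $P$. It is linear over polynomials symmetric in these variables.
\end{itemize}
The Schubert basis of $K_T(Gr(k,n))$ consists of the $G^\lambda=G^w$, where $w$ is the shortest permutation with $w\{1,\dots,k\}=\lambda$.

\subsection{Puzzles}
Fix $m\ge3$ \emph{colors} $1,\dots,m$. A horizontal edge of the square grid carries a \emph{label} $c^+$ or $c^-$, where $0\le c\le m$. A vertical edge carries a set of colors. There are two kinds of tiles:
\begin{center}
\begin{tikzpicture}[scale=1.4]
\draw (0,0) rectangle (1,1); \draw (0,1)--(1,0);
\node[left] at (0,.5) {$X$}; \node[right] at (1,.5) {$X'$};
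\node[above] at (.5,1) {$\gamma$}; \node[below] at (.5,0) {$\delta$};
\node[fill=white,inner sep=1pt] at (.5,.5) {$Y$};
\begin{scope}[xshift=3.5cm]
\draw[fill=black!12] (0,0) rectangle (1,1);
\node[left] at (0,.5) {$X$}; \node[right] at (1,.5) {$X$};
\node[above] at (.5,1) {$\gamma$}; \node[below] at (.5,0) {$\gamma$};
\end{scope}
\end{tikzpicture}
\end{center}
The second is the \emph{equivariant tile}. It is allowed if $\gamma=c^+$ for a color $c$ smaller than every element of $X$, or if $\gamma=0^+$ and $X=\no$.

The first consists of a lower triangle $(\delta,X,Y)$ and an upper triangle $(\gamma,X',Y)$, where $Y$ is a set of colors. A \emph{triangle} $(\gamma,X,Y)$ is one of the following, $c$ being a color:
\[
\begin{array}{c|c|c}
\gamma&\text{condition}&\inv(\gamma,Y)\\\hline
c^+&X=Y\sqcup\{c\}&\#\{a\in Y:a<c\}\\
c^-&Y=X\sqcup\{c\}&\#\{a\in Y:a>c\}\\
0^+&X=Y,\ |Y|\text{ odd}&(|Y|-1)/2\\
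0^-&X=Y,\ |Y|\text{ even}&|Y|/2
\end{array}
\]
Triangles with $\inv=0$ are allowed in both positions. The others are \emph{$K$-triangles}, and their use depends on an \emph{ordering}. This is a list of the labels $1^+,\dots,m^+,0^-$ such that the set $J$ of colors listed after $0^-$ is an initial segment of the colors, possibly empty. Appending the same list backwards, with signs changed, gives a total order $\prec$ on all labels. Put $h=|Y|$, $p=|Y\cap J|$ and
\begin{align*}
b(c^+,Y)&=\#\{a\in Y:a<c,\ c^+\prec a^+\}-[h\text{ even},\ c\notin J,\ 2p>h],\\
b(c^-,Y)&=\#\{a\in Y:a>c,\ c^+\prec a^+\}+[h\text{ even},\ c\in J,\ 2p\le h],\\
b(0^+,Y)&=\max\bigl(0,\,p-\tfrac{h+1}2\bigr),\qquad b(0^-,Y)=\min\bigl(p,\tfrac h2\bigr).
\end{align*}
We shall see that $0\le b\le\inv$. A lower triangle is allowed if $b=0$, and an upper triangle if $b=\inv$.

A \emph{puzzle} is a filling of a rectangle by allowed tiles with matching edges. Columns are numbered from left to right and, unless stated otherwise, rows from top to bottom. In column $i$ and row $j$, put $z=t_i/y_j$. The equivariant tile has weight $1-z$, and the other tile has weight
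\[
(-1)^{\inv(\gamma,Y)+\inv(\delta,Y)}\,z^{[\gamma\prec\delta]}.
\]
The weight of a puzzle is the product of the weights of its tiles. We write $\inv$ for the sum of the inversion numbers of its triangles, and $\eq$ for its number of equivariant tiles.

\subsection{The quantum theorem}
Let $\star$ be the product of $QK_T(Gr(k,n))$ and $Q$ its quantum parameter. Regard $G^\lambda(x;y)$ as an element of $K_T(Gr(k,n))[y^{\pm1}]$ and write
\[
G^\lambda(x;y)\star G^\mu(x;t)=\sum_{\nu,d}N^{\nu,d}_{\lambda,\mu}(t;y)\,Q^d\,G^\nu(x;t).
\]
The structure constants of the ring are the $N^{\nu,d}_{\lambda,\mu}(t;t)$.

We use three colors, ordered by
\begin{equation}\tag{Q}
0^-\prec3^+\prec1^+\prec2^+\prec2^-\prec1^-\prec3^-\prec0^+ .
\end{equation}
The allowed $K$-triangles $(\gamma,Y)$ are then
\begin{align*}
\text{lower: }&(2^+,1),\ (2^+,13),\ (2^-,23),\ (2^-,123),\ (1^-,13);\\
\text{upper: }&(3^+,1),\ (3^+,2),\ (3^+,12),\ (1^-,12),\ (0^+,123),\ (0^-,12),\ (0^-,13),\ (0^-,23).
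\end{align*}

\begin{thm}\label{thm:Q}
The coefficient $N^{\nu,d}_{\lambda,\mu}(t;y)$ vanishes unless $\mu$ contains the $d\times d$ square. If it does, the coefficient is the sum of the weights of the $n\times n$ puzzles with the following boundary:
\begin{itemize}
\item Top: $1^+$ at the positions in $\mu$, except for $2^-$ at the last $d$ of them; $3^-$ at the other positions, except for $2^+$ at the first $d$ of them.
\item Right: $\{1\}$ at the positions in $\lambda$, except for $\{3\}$ at the last $d$ of them; $\no$ elsewhere.
\item Bottom: $0^-$ at the positions in $\nu$, and $3^-$ elsewhere.
\item Left: $\no$ everywhere.
\end{itemize}
Each of these puzzles has $\inv-\eq=|\nu|+dn-|\lambda|-|\mu|$.
\end{thm}

\begin{cor}\label{cor:Q}
At $y=t$, a puzzle of nonzero weight is frozen, with weight $1$, below its diagonal $i=j$. So the rule becomes a cancellation-free sum over triangular puzzles, and
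\[
(-1)^{|\nu|+dn-|\lambda|-|\mu|}\,N^{\nu,d}_{\lambda,\mu}(t;t)\in\NN\Bigl[\frac{t_2}{t_1}-1,\dots,\frac{t_n}{t_{n-1}}-1\Bigr].
\]
\end{cor}

\begin{ex}
Take $Gr(2,4)$, $\lambda=\{1,3\}$, $\mu=\{2,4\}$ and $d=1$. The right side reads $\{1\},\no,\{3\},\no$. There are two puzzles, which we specify by their horizontal edges:
\[
\begin{array}{cccc}2^+&1^+&3^-&2^-\\0^-&2^+&3^-&2^-\\0^-&0^-&3^-&0^+\\0^-&0^-&3^-&3^-\\0^-&0^-&3^-&3^-\end{array}
\qquad\qquad
\begin{array}{cccc}2^+&1^+&3^-&2^-\\0^-&3^-&2^+&2^-\\0^-&3^-&0^-&0^+\\0^-&3^-&0^-&3^-\\0^-&3^-&0^-&3^-\end{array}
\]
Their weights are $\pm t_2t_4/(y_1y_2)$. The second contains the $K$-triangle $(2^+,13)$. At $y=t$ they give $\frac{t_4}{t_1}\,Q\,(1-G^{\{1,3\}})$, in agreement with the Chevalley formula of \cite{BCMP18}.
\end{ex}

\subsection{Theorems for flag varieties}
Assume $n\ge3$, which is no loss of generality, and use $n$ colors. Given $0\le r\le s\le n$, divide the positions into blocks
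\[
P_1=\{1,\dots,r\},\qquad P_2=\{r+1,\dots,s\},\qquad P_3=\{s+1,\dots,n\}.
\]
A permutation $v$ determines three words $v^{(a)}$, the $a$-th of which forgets the order of $v$ on $P_a$. Their $i$-th letters are given in terms of $c=v^{-1}(i)$ by
\[
\begin{array}{c|ccc}&c\in P_1&c\in P_2&c\in P_3\\\hline
v^{(1)}&0^-&c^-&c^-\\ v^{(2)}&c^+&0^+&c^-\\ v^{(3)}&\{c\}&\{c\}&\no\end{array}
\]
Let $u,v,w\in\mathcal S_n$, with $u$ increasing on $P_3$. We consider $n\times n$ puzzles in two cases.
\begin{itemize}
\item[(A)] Here $P=P_1$ and $v$ is increasing on $P_2$. The top is $v^{(2)}$, the bottom $w^{(1)}$, the right $u^{(3)}$, and the left is empty. The ordering is
\[n^+,\dots,(s+1)^+,\ 0^-,\ s^+,\dots,(r+1)^+,\ 1^+,\dots,r^+.\]
\item[(B)] Here $P=P_2$ and $v$ is increasing on $P_1$. The top is $v^{(1)}$, the bottom $w^{(2)}$, the left $u^{(3)}$, and the right is empty. Rows are numbered from bottom to top. The ordering is
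\[1^+,\dots,r^+,\ n^+,\dots,(r+1)^+,\ 0^-.\]
\end{itemize}
In case (B) the triangles are exactly those of \cite[Thm.~2]{KZJ3}. In case (A) with $r=0$ the puzzles are those of \cite{FGX}.

\begin{thm}\label{thm:flag}
In either case, let $u$ be decreasing on $P$ and $w$ increasing on $P$. Then the sum of the weights of the puzzles is the coefficient of $G^w(x;t)$ in $\Pi_P\bigl(G^u(x;y)\,G^v(x;t)\bigr)$. Each puzzle has $\inv-\eq=\ell(w)+\binom{|P|}2-\ell(u)-\ell(v)$.
\end{thm}

\begin{cor}\label{cor:flag}
Write $G^u(x;y)\,G^v(x;t)=\sum_wc^w_{u,v}(t;y)\,G^w(x;t)$. Suppose that the descents of $v$ lie in $\{r\}\cup\{s,s+1,\dots\}$, and that those of $u$ lie
\[
\text{\rm(A) in }\{r,r+1,\dots,s\}\qquad\text{or}\qquad\text{\rm(B) in }\{1,\dots,r\}\cup\{s\}.
\]
Let $\tilde u$ be $u$ reversed on $P$. Then $c^w_{u,v}=0$ unless $w$ is increasing on $P$, and in that case it is the sum of the weights of the puzzles for $\tilde u,v,w$. In particular $(-1)^{\ell(w)-\ell(u)-\ell(v)}c^w_{u,v}\in\NN[t_i/y_j-1]$. In case {\rm(A)} the rule remains cancellation-free at $y=t$, as in Corollary~\ref{cor:Q}.
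\end{cor}

Case (B) of the corollary is that of almost separated descents. Case (A) contains two-step flags and separated descents, and it allows $u$ any number of descents between $r$ and $s$.

In cohomology the same puzzles compute individual coefficients of further products. Let $\Sch_w$ denote the double Schubert polynomials.

\begin{thm}\label{thm:H}
In either case, let $u$ be arbitrary on $P$ and $w$ decreasing on $P$. Then the coefficient of $\Sch_w(x;t)$ in $\Sch_u(x;y)\,\Sch_v(x;t)$ is the sum, over the puzzles without $K$-triangles, of the product of $t_i-y_j$ over their equivariant tiles.
\end{thm}

\section{Definition of the integrable model}\label{sec:model}

\subsection{Two minuscule representations}
Fix an ordering. Put $N=m+1$, and let $\varepsilon_0,\dots,\varepsilon_m$ be an orthonormal basis of the weight space of type $D_N$. We identify edge states with weights as follows.
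\begin{itemize}
\item The label $c^\pm$ is $\pm\varepsilon_c$.
\item For a vertical edge $X$, let $\hat X$ be whichever of $X$ and $X\cup\{0\}$ has even size. Then $X$ is $\frac12\sum_c\varepsilon_c-\sum_{c\in\hat X}\varepsilon_c$.
\item A diagonal $Y$ is given by the same formula, with $\hat Y$ of odd size.
\end{itemize}
Labels and vertical edges are thus the weights of the vector representation $V$ and of a half-spin representation $S$. The triangle condition reads $Y=X+\gamma$, and such a $Y$ exists if and only if $(X,\gamma)=-\frac12$.

Let $I(Y)$ be the set of labels that form a triangle with $Y$. It contains exactly one of $c^+,c^-$ for each $0\le c\le m$. For $\gamma\in I(Y)$, let $\rho(\gamma,Y)$ be the number of elements of $I(Y)$ preceding $\gamma$.

Take as positive roots the $\gamma-\delta$ with $\gamma\prec\delta$ and $\gamma\ne-\delta$. Let $\alpha_1,\dots,\alpha_N$ be the simple roots and $-\alpha_0$ the highest root. Let $U$ be the quantum affine algebra at a transcendental $q$, with generators $E_i,F_i,K_i^{\pm1}$ ($0\le i\le N$) and coproduct
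\[
E_i\mapsto E_i\otimes K_i+1\otimes E_i,\qquad F_i\mapsto F_i\otimes1+K_i^{-1}\otimes F_i,\qquad K_i\mapsto K_i\otimes K_i.
\]
For $M=V$ or $S$, the fundamental module $M(\eta)$ has a basis indexed by the weights of $M$, with
\[
K_i\ket\beta=q^{(\alpha_i,\beta)}\ket\beta,\qquad E_i\ket\beta=\eta^{[i=0]}\ket{\beta+\alpha_i},\qquad F_i\ket\beta=\eta^{-[i=0]}\ket{\beta-\alpha_i}.
\]
A vector indexed by a non-weight is zero.

\subsection{The vector--spinor $R$-matrix}
Define $\check L(z):S\otimes V\to V\otimes S$ by
\[
\check L(z)\ket{X,\delta}=\begin{cases}q(1-z)\,\ket{\delta,X}&\text{if }(X,\delta)=\frac12,\\[1mm]
\sum_{\gamma\in I(Y)}L_{\gamma\delta}\,\ket{\gamma,Y-\gamma}&\text{if }Y=X+\delta\text{ is a diagonal,}\end{cases}
\]
where
\[
L_{\gamma\delta}=(-q)^{\rho(\delta,Y)-\rho(\gamma,Y)}\,\phi_{\gamma\delta},\qquad
\phi_{\gamma\delta}=\begin{cases}(1-q^2)\,z^{[\gamma\prec\delta]}&\text{if }\gamma\ne\delta,\\1-q^2z&\text{if }\gamma=\delta.\end{cases}
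\]
It maps the left and bottom edges of a square to its top and right edges.

\begin{prop}\label{prop:L}
$\check L(t/y)$ is a morphism of $U$-modules
\[S\bigl((-q)^N/y\bigr)\otimes V(1/t)\longrightarrow V(1/t)\otimes S\bigl((-q)^N/y\bigr).\]
\end{prop}

\begin{proof}
A weight-preserving map of finite-dimensional modules that commutes with $E_i$ also commutes with $F_i$, so we need only treat the $E_i$. Call a weight space \emph{large} if its weight is a diagonal $Y$. The other weight spaces have dimension one.

Let $i\ge1$ and $\alpha=\alpha_i$, and consider the space of weight $\beta$. If $(\alpha,\beta)\ge1$, or if $(\alpha,\beta)=0$ and the space is not large, then $E_i$ kills it on both sides.

If $(\alpha,\beta)=-1$, then $E_i$ acts on basis vectors by the reflection in $\alpha$, with coefficient $1$. This reflection reverses the order of two non-opposite labels only if they differ by $\pm\alpha$. No two elements of $I(Y)$ do so when $(\alpha,Y)\ne0$. So the matrix of $\check L$ is preserved.

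The remaining cases are $\beta=Y$ and $\beta=Y-\alpha$, for a diagonal $Y$ with $(\alpha,Y)=0$. Then $I(Y)$ contains exactly one pair with $\gamma_1=\gamma_2+\alpha$, and $\gamma_1\prec\gamma_2$ are consecutive in $I(Y)$. In these two cases, commutation with $E_i$ means respectively
\begin{align*}
L_{\gamma_1\delta}+qL_{\gamma_2\delta}&=q(1-z)\bigl(q[\delta=\gamma_1]+[\delta=\gamma_2]\bigr),\\
qL_{\gamma\gamma_1}+L_{\gamma\gamma_2}&=q(1-z)\bigl([\gamma=\gamma_1]+q[\gamma=\gamma_2]\bigr).
\end{align*}
Both follow by substituting the definition of $L_{\gamma\delta}$.

For $i=0$, multiply the basis vector of the first label by $(-q)^Nz$, and that of the last label by the inverse of this factor. In the new basis, $\check L$ is given by the same formula for the order in which these two labels are exchanged. For that order $\alpha_0$ is a simple root, and $E_0$ acts on both modules with all coefficients equal to $(-q)^N/y$. The previous argument then applies.
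\end{proof}

\subsection{The Yang--Baxter equation}\label{sec:ybe}
For generic spectral parameters, a tensor product of fundamental $U$-modules is irreducible, and its isomorphism class does not depend on the order of the factors \cite{CP,Kas}. Hence there is a unique morphism
\[\check R:M(\eta)\otimes M(\eta')\to M(\eta')\otimes M(\eta)\]
fixing the product of the highest weight vectors.

Composing copies of $\check L$ over a rectangle gives a morphism $\cZ$. Its input is the left side followed by the bottom, and its output is the top followed by the right side. Both are read from the north-west corner to the south-east corner. For two adjacent columns, or two adjacent rows, we have
\begin{equation}\label{eq:ybe}
\check R\,\cZ=\cZ^{\mathrm{swap}}\,\check R,
\end{equation}
where $\cZ^{\mathrm{swap}}$ has the two parameters exchanged. Indeed, both sides are morphisms from an irreducible module, and both multiply the product of the highest weight vectors by $\prod_{i,j}q(1-t_i/y_j)$.

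We need only the following well-known entries of $\check R$.

\begin{lem}\label{lem:R}
Put $\zeta=\eta'/\eta$. Then $\check R\ket{\beta,\beta}=\ket{\beta,\beta}$ for every weight $\beta$. If $\beta-\beta'$ is a positive root, then
\begin{align*}
(1-q^2\zeta)\,\check R\ket{\beta,\beta'}&=(1-q^2)\ket{\beta,\beta'}+q(1-\zeta)\ket{\beta',\beta},\\
(1-q^2\zeta)\,\check R\ket{\beta',\beta}&=(1-q^2)\zeta\ket{\beta',\beta}+q(1-\zeta)\ket{\beta,\beta'}.
\end{align*}
\end{lem}

\begin{proof}
Each $\ket{\beta,\beta}$ is obtained from the highest one by operators $F_i^2$ with $i\ge1$, so it is fixed.

The vectors $\ket{\beta,\beta'}$ and $\ket{\beta',\beta}$ span a weight space. If $i\geq1$ and $\beta-\beta'\ne\alpha_i$, a power of $E_i$ or $F_i$ sends them to their reflections in $\alpha_i$, multiplied by the same nonzero scalar. So the $2\times2$ matrix of $\check R$ is unchanged by this reflection. Such reflections can make $\beta-\beta'$ a simple root, and they can also make it the highest root.

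In the first case, applying $E_i$ to $\ket{\beta',\beta'}$ shows that $\check R$ fixes $\ket{\beta,\beta'}+q\ket{\beta',\beta}$. In the second, applying $E_0$ to $\ket{\beta,\beta}$ shows that $\check R$ maps $q\zeta\ket{\beta,\beta'}+\ket{\beta',\beta}$ to $q\ket{\beta,\beta'}+\zeta\ket{\beta',\beta}$. These two conditions give the stated matrix.
\end{proof}

\subsection{Reduction to puzzles}
We now rescale $\check L$ by a twist and a gauge factor, and then set $q=0$.

To define the twist, attach the vector $\mathbf h+\sum_{c\in\hat X}\mathbf e_c$ to a vertical edge $X$, and the vector $\mathbf v\mp\mathbf e_c$ to the label $c^\pm$. For every nonzero entry of $\check L$, the input and output vectors have the same sum. Define a skew form $\omega$ by the following values, for colors $a,c$:
\begin{gather*}
\omega(\mathbf e_a,\mathbf e_c)=\sgn(a-c),\qquad \omega(\mathbf e_c,\mathbf v)=1,\qquad\omega(\mathbf e_0,\mathbf e_c)=\omega(\mathbf e_0,\mathbf v)=0,\\
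\omega(\mathbf h,\mathbf e_c)=\omega(\mathbf h,\mathbf e_0)=\tfrac12,\qquad\omega(\mathbf h,\mathbf v)=-\tfrac12.
\end{gather*}
Then
\begin{align*}
\omega(X,c^+)&=2\#\{a\in X:a<c\}-[c\notin X],&\omega(X,0^+)&=|X|-1,\\
\omega(X,c^-)&=2\#\{a\in X:a>c\}+[c\in X],&\omega(X,0^-)&=|X|.
\end{align*}
Hence $\omega(X,\gamma)=2\inv(\gamma,Y)$ if $(\gamma,X,Y)$ is a triangle. If there is no such triangle, then $\omega(X,\gamma)\ge-1$, with equality exactly when the equivariant tile is allowed.

For a path of edges $e_1,e_2,\dots$ from north-west to south-east, put $\Phi=\frac12\sum_{i<j}\omega(e_i,e_j)$. Moving the path across a square, from $(X,\delta)$ to $(\gamma,X')$, lowers $\Phi$ by
\[\psi=\tfrac12\omega(X,\delta)+\tfrac12\omega(X',\gamma).\]
So $\psi$ sums over a rectangle to $\Phi(\text{input})-\Phi(\text{output})$. In particular, every puzzle satisfies
\begin{equation}\label{eq:charge}
\inv-\eq=\Phi(\text{input})-\Phi(\text{output}).
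\end{equation}

Define a relation $\lhd$ by the following list, for colors $a<c$ and for any color $c$ respectively:
\[
a^+\lhd c^+,\quad a^+\lhd c^-,\quad a^-\lhd c^-,\quad\{a\}\lhd\{c\};\qquad\quad c^+\lhd0^\pm,\quad 0^\pm\lhd c^-,\quad\{c\}\lhd\no.
\]
If $e\lhd e'$, then $e-e'$ is a root and $\omega(e,e')=-1$. So replacing consecutive edges $e',e$ of a path by $e,e'$ lowers $\Phi$ by $1$. We call two states \emph{comparable} if they are equal or related by $\lhd$.

The gauge factor is supplied by the next lemma.

\begin{lem}\label{lem:gauge}
There are integer-valued functions $g,H,H'$ such that every triangle $(\gamma,X,Y)$ satisfies $0\le b\le\inv$ and
\[\inv(\gamma,Y)-2b(\gamma,Y)+\rho(\gamma,Y)=g(\gamma)+H(X)+H'(Y).\]
\end{lem}

\begin{proof}
Colors in $J$ are smaller than the other colors and are listed after them. If the bracket in $b(c^+,Y)$ equals $1$, then $Y$ meets $J$, so the count before the bracket is positive. If the bracket in $b(c^-,Y)$ equals $1$, then $Y\not\subset J$, so some inversion is missing from the count before the bracket. The remaining bounds are clear.

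Put $\epsilon=[h\text{ even}]$. Up to constants depending only on the label,
\[
\rho(c^\pm,Y)=-\#\{a\in Y:a^+\prec c^+\}+\epsilon[c\in J],\qquad\rho(0^\pm,Y)=p-h.
\]
Let $\Delta(Y)$ be the number of pairs $a<c$ in $Y$ with $c^+\prec a^+$. Up to such constants, $\inv-2b+\rho+\Delta(X)-\Delta(Y)$ equals
\[
\begin{array}{ll}
\epsilon\bigl([c\in J]+2[c\notin J][2p>h]\bigr)&\text{for }c^+,\\[1mm]
-h+\epsilon[c\in J]\bigl(1-2[2p\le h]\bigr)&\text{for }c^-,\\[1mm]
-\bigl|p-\frac{h+1}2\bigr|&\text{for }0^+,\\[1mm]
-h+\bigl|p-\frac h2\bigr|&\text{for }0^-.
\end{array}
\]
Write $h'=|X|$ and $p'=|X\cap J|$. In the four cases $(h',p')$ is $(h+1,p+[c\in J])$, $(h-1,p-[c\in J])$, $(h,p)$ and $(h,p)$. In each case the expression above is therefore equal to
\[
\Bigl(\bigl\lfloor h'^2/4\bigr\rfloor+[h'\text{ odd}]\min(p',h'+1-p')\Bigr)-\Bigl(\bigl\lfloor(h+1)^2/4\bigr\rfloor+\epsilon\min(p,h-p)\Bigr).
\]
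This is a function of $X$ plus a function of $Y$.
\end{proof}

Multiply each entry of $\check L$ by $q^\psi(-q)^{g(\gamma)+H(X')-g(\delta)-H(X)}$. By Lemma~\ref{lem:gauge}, the two kinds of entries become
\[
q^{\omega(X,\delta)+1}(1-z)\qquad\text{and}\qquad(-1)^{\inv(\gamma,Y)+\inv(\delta,Y)}\,q^{2b(\delta,Y)+2\inv(\gamma,Y)-2b(\gamma,Y)}\,\phi_{\gamma\delta}.
\]
These are polynomials in $q$. At $q=0$ they are the weights of the allowed tiles, and they vanish for the forbidden ones. The gauge factors cancel along internal edges. Hence the sum $Z$ of the weights of all puzzles with a given boundary is
\begin{equation}\label{eq:limit}
Z=\lim_{q\to0}\ q^{\Phi(\text{input})-\Phi(\text{output})}\,\Gamma\,\cZ,
\end{equation}
where $\cZ$ stands for the corresponding matrix entry. The factor $\Gamma$ is unchanged when the states on any one side are permuted.

\subsection{Exchange relations}
Write $Z^w_v$ when the top word is $v$ and the bottom word is $w$. Let $\zeta=t_i/t_{i+1}$. For a word $v$ with $v_i,v_{i+1}$ comparable, put
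\[
R^v_v=\zeta^{[v_{i+1}\prec v_i]},\qquad R^{s_iv}_v=(1-\zeta)\,[v_{i+1}\lhd v_i]\quad\text{if }s_iv\ne v,
\]
and let the other $R^{v'}_v$ be zero. For vertical edges of size at most one, put $\{c\}^\flat=c^+$ and $\no^\flat=0^-$.

\begin{prop}\label{prop:ex}
{\rm(a)} If $v_i,v_{i+1}$ are comparable, and so are $w_i,w_{i+1}$, then
\[\sum_{v'}R^{v'}_vZ^w_{v'}=\sum_{w'}s_i(Z^{w'}_v)\,R^w_{w'}.\]
{\rm(b)} Let one vertical side be empty, and let the other carry a word $u$ with $u_{j+1}\lhd u_j$. Number the rows downwards if $u$ is on the right, and upwards if it is on the left. Then $Z_{s_ju}=D^y_jZ_u$ if $u$ is on the right and $u_j^\flat\prec u_{j+1}^\flat$, or if $u$ is on the left and $u_{j+1}^\flat\prec u_j^\flat$. Otherwise $Z_{s_ju}=(D^y_j-1)Z_u$.
\end{prop}

\begin{proof}
Take a matrix entry of \eqref{eq:ybe} and use \eqref{eq:limit}. The twist multiplies one of the two off-diagonal entries in Lemma~\ref{lem:R} by $q^{-1}$ and the other by $q$, so they tend to $1-\zeta$ and $0$. The diagonal entry tends to $1$ if the higher weight comes first, and to $\zeta$ otherwise. This gives (a).

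In (b), $\check R$ acts trivially on the empty side. If $u$ is on the right, we obtain
\[Z_u|_{y_j\leftrightarrow y_{j+1}}=(y_j/y_{j+1})^{e}\,Z_u+(1-y_j/y_{j+1})\,Z_{s_ju},\]
where $e=1$ if the upper of the two letters has the lower weight, and $e=0$ otherwise. If $u$ is on the left, we obtain the same equation after exchanging $y_j$ and $y_{j+1}$. As weights, $X+X^\flat$ is independent of $X$. So $e=1$ precisely under the stated conditions, and solving for $Z_{s_ju}$ proves (b).
\end{proof}

For all the bottom words in our theorems, any two letters are comparable and $\lhd$ agrees with $\prec$. We identify such a word with the corresponding shortest permutation $w$. Then \eqref{eq:left} reads $s_iG^w=\sum_{w'}R^{w'}_wG^{w'}$. Put
\[T(v)=\sum_wZ^w_v\,G^w.\]
Proposition~\ref{prop:ex}(a) says that $s_iT(v)=\sum_{v'}R^{v'}_vT(v')$. Suppose that the top letters $v_i,v_{i+1}$ are comparable, and that $\lhd$ agrees with $\prec$ on them. Then
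\begin{equation}\label{eq:T}
T(s_iv)=D_iT(v)\quad\text{if }v_{i+1}\lhd v_i,\qquad\qquad s_iT(v)=T(v)\quad\text{otherwise.}
\end{equation}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Preliminaries}
Three observations follow directly from the list of tiles.
\begin{itemize}
\item[(F1)] Suppose a tile has an empty left edge and a top label of sign $-$. Then it has the same label at the bottom, an empty right edge, and weight $1$.
\item[(F2)] Suppose a tile has top label $c^+$ and the color $c$ is not in its right edge, or it has top label $0^+$ and an empty right edge. Then it is equivariant.
\item[(F3)] Each color $c$ travels along paths from boundary to boundary. They move right across the vertical edges containing $c$, down across the labels $c^+$, and up across the labels $c^-$.
\end{itemize}

\begin{lem}\label{lem:inv}
Let $W\subset\mathcal S_n$ be generated by simple reflections. Let $f=\sum f_wG^w$ be $W$-invariant, where $w$ runs over one $W$-orbit of words. If $f_w=0$ for the shortest $w$ in the orbit, then $f=0$.
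\end{lem}

\begin{proof}
Let $s_i\in W$ and let $s_iw$ be longer than $w$. By \eqref{eq:left}, $f_w=s_i(f_w)+(1-\zeta)s_i(f_{s_iw})$. So $f_w=0$ implies $f_{s_iw}=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Q}}\label{sec:proofQ}
Let $\chi$ denote the pushforward to a point, and let $w_0$ be the longest element of $\mathcal S_n$. The classes $\cO_\kappa=w_0G^{w_0\kappa}$ form the opposite Schubert basis of $K_T(Gr(k,n))$. Its dual basis under $\chi$ is
\[\xi^\kappa=G^\kappa\,x_1\cdots x_k\prod_{i\in\kappa}t_i^{-1};\]
see \cite[\S2.1]{WZJ}. Let $W_L=\mathcal S_l\times\mathcal S_k$ be the stabilizer of $\bullet$, with longest element $w_L$. Its orbits on frames are the level sets of $\dist(\kappa)=\#\{i\in\kappa:i\le l\}$.

We quote two facts. First, $\mathcal S_n$ acts on the quantum ring by automorphisms fixing $Q$ \cite{MNS}. Second, the equivariant Seidel formula \cite{BCP} (see also \cite{IKN}) gives, for the point class $G^\bullet$,
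\begin{equation}\label{eq:seidel}
G^\bullet\star\cO_\kappa=Q^{\dist(\kappa)}\,w_LG^{w_L\kappa}.
\end{equation}
The right side involves the Schubert variety with the same central fixed point $\kappa$, taken for the cyclically rotated flag. We write $(\,\cdot\,)_d$ for the coefficient of $Q^d$.

\subsubsection{Vanishing}
Let $\mathcal M$ be the span of the $G^\mu$ such that $\mu$ does not contain the $d\times d$ square. This condition means $\dist(w_0\mu)<d$. By \eqref{eq:left}, $\mathcal M$ is stable under $\mathcal S_n$, so it is also spanned by the $\cO_\kappa$ with $\dist(\kappa)<d$. Hence $(G^\bullet\star\mathcal M)_d=0$ by \eqref{eq:seidel}.

The $\mathcal S_n$-translates of $G^\bullet$ span $K_T(Gr(k,n))$ over the field of fractions. Therefore $(\alpha\star\mathcal M)_d=0$ for every class $\alpha$, which is the first assertion of the theorem.

\subsubsection{Reduction to one top word}
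From now on $d\le\min(k,l)$ and $\alpha=G^\lambda(x;y)$. This class is $\mathcal S_n$-invariant, so $(\alpha\star\cdot\,)_d$ commutes with the $D_i$.

The diagram $\mu$ contains the $d\times d$ square exactly when every $2^+$ in its top word precedes every $2^-$. Any such $\mu$ is reached from $\bullet$ by removing boxes. Each removal interchanges two letters as in the first case of \eqref{eq:T}, and never interchanges $2^+$ with $2^-$. It is therefore enough to prove
\begin{equation}\label{eq:goal}
T(v_\bullet)=(\alpha\star G^\bullet)_d,\qquad v_\bullet=(2^+)^d(3^-)^{l-d}(1^+)^{k-d}(2^-)^d.
\end{equation}
Both sides are $W_L$-invariant, the left side by \eqref{eq:T}. Expand $\alpha=\sum_\kappa\chi(\alpha\xi^\kappa)\cO_\kappa$, use \eqref{eq:seidel}, and apply $w_L$. This gives
\begin{equation}\label{eq:rhs}
(\alpha\star G^\bullet)_d=\sum_{\dist(\kappa)=d}w_L\bigl(\chi(\alpha\xi^\kappa)\bigr)\,G^{w_L\kappa}.
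\end{equation}
Put
\[
v_0=(3^-)^{l-d}(2^+)^d(2^-)^d(1^+)^{k-d},\qquad\kappa_0=\{l-d+1,\dots,l\}\cup\{l+d+1,\dots,n\}.
\]
The smallest diagram with $\dist=d$ is $w_L\kappa_0$.

\begin{lem}\label{lem:key}
$T(v_0)=F\,G^{\kappa_0}$, where $F=\chi(\alpha\xi^{\kappa_0})$.
\end{lem}

Assume the lemma for the moment. The word $v_\bullet$ is obtained from $v_0$ by $d(n-2d)$ interchanges, each of $3^-2^+$ or of $2^-1^+$. Their product $\sigma$ lies in $W_L$. By \eqref{eq:T}, $T(v_\bullet)$ is obtained from $F\,G^{\kappa_0}$ by the corresponding operators $D_i$, so it involves only diagrams with $\dist=d$.

The same interchanges take $\kappa_0$ to $w_L\kappa_0$, removing one box each. When $s_i$ removes a box from $\nu$, we have $D_i(fG^\nu)=s_i(f)\,G^{s_i\nu}$ plus a multiple of $G^\nu$. So the coefficient of $G^{w_L\kappa_0}$ in $T(v_\bullet)$ is $\sigma(F)$. This equals $w_L(F)$, because the stabilizer of $\kappa_0$ in $W_L$ fixes $\xi^{\kappa_0}$. Comparing with \eqref{eq:rhs} and applying Lemma~\ref{lem:inv} proves \eqref{eq:goal}.

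\subsubsection{Proof of Lemma~\ref{lem:key}}
The Schubert variety of $\kappa_0$ is a copy of $Gr(d,2d)$ with parameters $t_{l-d+1},\dots,t_{l+d}$. Let $\chi'$ denote its pushforward to a point, $x'_1,\dots,x'_d$ its Chern roots, and $\xi'$ its classes defined like $\xi$.

We allow the right word to be any rearrangement of $u_0=\no^l\{3\}^d\{1\}^{k-d}$, and identify it with the corresponding shortest permutation $u$. We claim that
\begin{equation}\label{eq:claim}
T(v_0)=\chi'\Bigl(G^u(t_{l+d+1},\dots,t_n,x'_1,\dots,x'_d;y)\ \xi'^{\{1,\dots,d\}}\Bigr)\,G^{\kappa_0}.
\end{equation}
For the word of $\lambda$ this is the lemma. Since $0^-\prec3^+\prec1^+$, Proposition~\ref{prop:ex}(b) reduces \eqref{eq:claim} to $u=u_0$. With $f(x)=\prod_{j\le l}(1-x/y_j)$, the polynomial in \eqref{eq:claim} is then
\[
\prod_{i>l+d}\ \prod_{j\le l+d}(1-t_i/y_j)\ \cdot\ f(x'_1)\cdots f(x'_d).
\]
The first $l-d$ columns are frozen by (F1). We examine the others from right to left, recalling that the bottom boundary contains only $0^-$ and $3^-$.

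\emph{(i) Columns with top label $1^+$.} Suppose that the right edges of such a column are $\no$ or $\{3\}$ in rows $\le l+d$, then $\{1\}$ in the next $a\ge1$ rows, then $\no$. By (F2) the first $l+d$ tiles are equivariant.

The next tile has an empty diagonal, so its bottom label is $0^-$ or some $c^+$ with $c$ a color. Of these, only $1^+$ can be the top label of a tile with right edge $\{1\}$. So the label $1^+$ continues down to the last of the $a$ rows. From that row on, all bottom labels are $0^-$, since by (F2) a label $c^+$ would persist to the boundary.

The left edges thus have the same form as the right edges, with $a-1$ in place of $a$. The non-equivariant tiles have weight $1$. By induction these $k-d$ columns are frozen, have bottom label $0^-$, and contribute the double product above. By (F3), color $1$ does not occur further left.

\emph{(ii) Columns with top label $2^-$.} Suppose that the right edges are $\no$ or $\{2\}$ in rows $\le l$, then $\{3\}$ in the next $a\ge1$ rows, then $\no$.

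In rows $\le l$, a tile with top label $2^-$ or $0^+$ is equivariant or has diagonal $\{2\}$. The lower triangle $(3^+,2)$ is forbidden. So all labels in these rows are $2^-$ or $0^+$, and all left edges are $\no$ or $\{2\}$.

A tile with right edge $\{3\}$ cannot have top label $3^-$. Nor can it have top label $2^-$, because the upper triangle $(2^-,23)$ is forbidden. Below row $l$ the label $2^+$ cannot occur, since by (F2) it would persist to the boundary. So the $a$ tiles with right edge $\{3\}$ all have top label $0^+$. From the last of them on, all bottom labels are $3^-$, since $0^+$ would also persist.

The left edges again have the same form, with $a-1$ in place of $a$. By induction these $d$ columns have bottom label $3^-$, and below row $l$ they are frozen with weight $1$.

\emph{(iii) Columns with top label $2^+$.} All $l$ bottom labels $3^-$ are now accounted for, so the bottom word is that of $\kappa_0$. It remains to compute $\sum_\tau A_\tau B_\tau$, where $\tau$ runs over the $d$-element subsets of $\{1,\dots,l\}$, recording the rows in which color $2$ leaves column $l$.

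Here $A_\tau$ is the partition function of $d$ columns with top $(2^+)^d$, bottom $(0^-)^d$, empty left side and right side $\tau$. The factor $B_\tau$ is that of $d$ columns and $l$ rows, with top $(2^-)^d$, bottom $(0^+)^d$, left side $\tau$ and empty right side.

Let $A'_\tau$ be defined like $A_\tau$, but with $l$ rows, top $(0^+)^d$ and bottom $(2^-)^d$. Then
\[A_\tau=G^\tau(t_{l-d+1},\dots,t_l;y)=A'_\tau.\]
Indeed, since $0^-\prec2^+$, Proposition~\ref{prop:ex}(b) reduces each equality to the case where $\tau$ consists of the last $d$ rows of the grid in question. In that case the arguments of (i) and (ii), with color $2$ in place of $1$ and $3$, show that the first $d$ rows from the bottom are frozen with weight $1$ and that all other tiles are equivariant.

Therefore $\sum_\tau A_\tau B_\tau$ is the partition function of $l$ rows and $2d$ columns, with empty vertical sides, top $(0^+)^d(2^-)^d$ and bottom $(2^-)^d(0^+)^d$.

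To evaluate it, let the top and bottom be arbitrary rearrangements $v,w$ of these words. Identify each with the frame formed by the positions of $0^+$. We have $0^+\lhd2^-$ but $2^-\prec0^+$. Using this, \eqref{eq:left} and the definition of $\xi'$ give $s_i\xi'^v=\sum_{v'}R^{v'}_v\xi'^{v'}$. By Proposition~\ref{prop:ex}(a), the linear map $\xi'^v\mapsto\sum_wZ^w_v\xi'^w$ commutes with $\mathcal S_{2d}$.

For $v=(2^-)^d(0^+)^d$, the class $\xi'^v$ is the point class. The puzzle is then frozen by (F1) and (F2), with weight $f(t_{l+1})\cdots f(t_{l+d})$. The translates of the point class span, so the map is multiplication by $f(x'_1)\cdots f(x'_d)$.

Finally, $\chi'(\xi'^w)$ is $1$ for the point class and $0$ for the other $w$. Hence
\[\sum_\tau A_\tau B_\tau=\chi'\bigl(f(x'_1)\cdots f(x'_d)\,\xi'^{\{1,\dots,d\}}\bigr).\]
This proves \eqref{eq:claim}, and with it the lemma.

\subsubsection{The sign}
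By \eqref{eq:charge}, $\inv-\eq=|\nu|-|\lambda|-|\mu|+C$, where $C$ depends only on $k,n,d$. The formula also holds for the words $u_0$ and $v_0$, if we assign them the sizes $kl+d(k-d)$ and $kl+d(n-2d)$ obtained by counting interchanges.

For these words and $\nu=\kappa_0$, which has $kl-d^2$ boxes, take $\tau=\{l-d+1,\dots,l\}$ above. The factor $B_\tau$ has a filling without equivariant tiles, in which the paths are nested hooks. The resulting puzzle has $\inv=0$ and $\eq=(k-d)(l+d)+d(l-d)$. This gives $C=dn$ and completes the proof of Theorem~\ref{thm:Q}.\qed

\subsection{Proof of Theorem~\ref{thm:flag}}
Let $u_0$ be the permutation with word $\no^{n-s}\{s\}\cdots\{1\}$, so that
\[G^{u_0}(x;y)=\prod_{c\le s}\ \prod_{j\le n-c}(1-x_c/y_j).\]
If $u$ is decreasing on $P$, its word is reached from that of $u_0$ by interchanges $u_{j+1}\lhd u_j$ which never involve two colors of $P$. For both orderings, each such interchange acts on $Z$ by $D^y_j$, by Proposition~\ref{prop:ex}(b). So we may take $u=u_0$.

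On the letters of the top words, $\lhd$ agrees with $\prec$. By \eqref{eq:T} we may take $v=v_0$, the longest permutation increasing on $P'$. Here $P'=P_2$ in case (A) and $P'=P_1$ in case (B).

Let $W$ be the group permuting the columns $v_0(P')$. Both $T(v_0)$ and $\Pi_P(G^{u_0}(x;y)G^{v_0})$ are $W$-invariant. The permutations $\ge v_0$ form the set $Wv_0$. So the second expression is supported on the $W$-orbit of $\bar v_0$, which is $v_0$ sorted on $P$. Its coefficient at $\bar v_0$ is
\begin{equation}\label{eq:init}
\prod_{c\le s}\ \prod_{j\le n-c}(1-t_{v_0(c)}/y_j).
\end{equation}
By Lemma~\ref{lem:inv}, it is enough to show the same for $T(v_0)$. Each color now forms a single path.

\emph{Case (A).} The top word is $n^-\cdots(s+1)^-(0^+)^{s-r}r^+\cdots1^+$. Each color $c\le s$ exits on the right in row $n+1-c$. The first $n-s$ columns are frozen by (F1).

Take the last $r$ columns from right to left. By (F2), the column with top label $c^+$ is equivariant down to row $n-c$. In every lower row the diagonal is empty and the bottom label is $0^-$, since a label $a^+$ would persist to the boundary. These columns use up the labels $0^-$ of the bottom word. So the colors of $P_2$ lie under the remaining $s-r$ columns, as required.

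Suppose these colors are in increasing order, and continue from right to left. Each color $c$ must rise straight to row $n+1-c$ and turn right. By (F2), the tiles above the turn are equivariant.

\emph{Case (B).} The top word is $n^-\cdots(r+1)^-(0^-)^r$. Each color $c\le s$ enters on the left in row $n+1-c$, which is the $c$-th row from the top. We go from left to right.

By (F3), each color $c>s$ crosses its column vertically. Each color $c\in P_2$ turns upwards on reaching its column. No color is available below the turn, so the tiles there are equivariant, with label $0^+$. These columns use up the labels $0^+$ of the bottom word. So the colors of $P_1$ lie under the last $r$ columns, as required.

If these colors are in increasing order, each of them turns downwards on reaching its column and descends through equivariant tiles.

In both cases there is a unique puzzle with bottom $\bar v_0$. Its equivariant tiles lie in the columns $v_0(c)$, $c\le s$, and rows $j\le n-c$. It has no $K$-triangle, and by the choice of ordering no tile carries a factor $z$. So its weight is \eqref{eq:init}.

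This puzzle has $\inv=0$ and $\eq=\ell(u_0)$, while $\ell(\bar v_0)=\ell(v_0)-\binom{|P|}2$. Together with \eqref{eq:charge}, this gives the formula for $\inv-\eq$. The argument for that formula does not require $u$ to be decreasing on $P$.\qed

\subsection{Proof of Theorem~\ref{thm:H}}
For any $u'$, let $C_{u'}$ be the sum of the $c^{w'}_{u',v}$ over all $w'$ obtained by rearranging $w$ on $P$. By Theorem~\ref{thm:flag}, $Z_{u_0}=C_{u_0}$. Each step of Proposition~\ref{prop:ex}(b) applies $D^y_j$ or $D^y_j-1$. By induction, $Z_u$ equals $C_u$ plus an integer combination of the $C_{u'}$ with $\ell(u')>\ell(u)$.

Replace each variable $a$ by $\exp(-\epsilon a)$. Then $c^{w'}_{u',v}$ has order at least $\ell(u')+\ell(v)-\ell(w')$ in $\epsilon$, and its term of that order is the double Schubert coefficient. Put $e=\ell(u)+\ell(v)-\ell(w)$. Since $w$ is the longest of the $w'$, the coefficient of $\epsilon^e$ in $Z_u$ is the one we want.

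A puzzle has order $\eq=e+\inv$. So exactly the puzzles without $K$-triangles contribute, each with the product of its factors $t_i-y_j$.\qed

\subsection{Proof of the corollaries}
The weight of a puzzle is $(-1)^{\inv-\eq}$ times a product of factors $z-1$ and $z=1+(z-1)$. For Corollary~\ref{cor:flag}, note that $G^u$ and $G^v$ are symmetric in the variables indexed by $P$. Hence $G^u(x;y)G^v=\Pi_P(G^{\tilde u}(x;y)G^v)$, and $\ell(\tilde u)=\ell(u)+\binom{|P|}2$. This proves the statements for independent alphabets.

Now set $y=t$ in Theorem~\ref{thm:Q} or in case (A), where the left side is empty. A puzzle of nonzero weight has no equivariant tile with $i=j$. We claim that in row $j$ the first $j$ bottom labels have sign $-$.

Assume this for row $j-1$. By (F1), the first $j-1$ tiles of row $j$ are frozen with weight $1$. The next tile has an empty left edge and is not equivariant, so its bottom label has sign $-$. The claim follows by induction.

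All nontrivial factors therefore have $z=t_i/t_j$ with $i>j$. For these, $z-1$ is a polynomial with nonnegative integer coefficients in the $t_{a+1}/t_a-1$.\qed

\section{Discussion}\label{sec:disc}

\subsection{Geometric motivation}
The following picture suggested the boundary conditions; it is not used in the proofs. A horizontal cut through a puzzle describes two subspaces lying between a common kernel and a common span, with flags inside the kernel and outside the span. Each row intersects one of the two subspaces with a hyperplane, while the other is read off at the bottom. In Theorem~\ref{thm:Q}, the kernel and span are those of a rational curve of degree $d$ \cite{BKT}. The letters $2^+$ and $2^-$ place the two subspaces in general position between them.

\subsection{What remains open}\label{sec:open}
Theorem~\ref{thm:Q} settles the problem for Grassmannians of type $A$. It says nothing about quantum $K$-theory of other flag varieties.

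In case (B) the rows appear in the order opposite to that used in the proof of the corollaries, and cancellations do occur at $y=t$. For example, take $r=s=1$, $u=312$, $v=123$ and $w=213$. The two puzzles then have weights $1-t_1/t_2$ and $t_1/t_2-1$. So we obtain an equivariant rule for almost separated descents, but not one that displays the positivity of \cite{AGM}. Finding such a rule remains open, as does the corresponding problem for three-step flags.

\end{document}
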